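# Explicit List Recovery with Linear List Size: Near-Optimal Lossless Expanders and Extractors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct explicit codes whose output list size and alphabet size are both $O(\ell)$, for every input list size $\ell$. For $n$-bit messages the block length is $n^{O(\log\log n)}$. The construction gives unbalanced lossless expanders with right side $O(KD)$, and extractors with optimal entropy loss and seed length $O(\log n\log\log n)$. Previous constructions needed seed length about $\log^2 n$. We also obtain lossless expanders of nearly linear degree, and extractors with seed length $\log n+O(\log\log n)$ that extract 99% of the entropy. Finally, for constant $\ell$ we construct capacity-achieving codes with list size $O(\ell)$ and alphabet size $\mathrm{poly}(\ell)$.

## 1. Introduction

A code is *$(\rho,\ell,L)$-list-recoverable* if, given a list of $\ell$ symbols at each coordinate, at most $L$ codewords agree with the lists on at least a $1-\rho$ fraction of coordinates. Li and Shagrithaya [LS25] proved that linear codes of rate $R$ within $\varepsilon$ of capacity need $L\ge \ell^{\Omega(R/\varepsilon)}$. Following Doron and Wootters [DW22], they asked for explicit codes with $L=O(\ell)$ and alphabet size $\mathrm{poly}(\ell)$. We study this problem both for constant $\ell$ and for arbitrarily large $\ell$, where it becomes the problem of constructing lossless expanders and extractors.

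Logarithms are base 2. A *seeded map* is a family $F_y:\{0,1\}^n\to\{0,1\}^m$ indexed by $y\in\{0,1\}^d$. It defines the code $x\mapsto(F_y(x))_y$, of length $D=2^d$ and alphabet size $2^m$. *Explicit* means computable in time polynomial in $n$ and the reciprocals of the error parameters.

**Definition.** $F$ is a *$(k,r,\varepsilon)$-hash* if every set $X$ with $|X|\le2^k$ has subsets $X_y$ such that $\mathbb E_y|X_y|\ge(1-\varepsilon)|X|$ and $F_y$ is at most $2^r$-to-one on $X_y$.

For $r=0$ this says that the graph $x\sim(y,F_y(x))$ is a *lossless expander*: sets of size at most $K=2^k$ expand by a factor $(1-\varepsilon)D$.

Suppose $|X|\le 2^k$ and every message in $X$ has agreement at least $\alpha$ with lists of size $\ell$. Then $\alpha|X|\le\varepsilon|X|+2^r\ell$. So, for integer $k$ and $\alpha>\varepsilon$, the code is
$$\Big(1-\alpha,\ \ell,\ \frac{2^r\ell}{\alpha-\varepsilon}\Big)\text{-list-recoverable whenever }\frac{2^r\ell}{\alpha-\varepsilon}<2^k.\tag{1}$$

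Let $Y$ denote a uniform seed. $F$ is a *$(k,\varepsilon)$-extractor* if $F_Y(X)$ is $\varepsilon$-close to uniform whenever $H_\infty(X)\ge k$. It is *strong* if the same holds for $(Y,F_Y(X))$.

### Previous results

Here the error is constant.

* **Optimal output length.** Random maps give lossless expanders with $m=k+O(1)$ and extractors with $m=k-O(1)$, both with $d=\log n+O(1)$. Achieving this explicitly with $d=O(\log n)$ is a long-standing problem (see [Vad12]). Guruswami, Umans and Vadhan [GUV09] extract all the entropy with $d=O(\log n+\log^2k)$. The lossless expanders of [CRVW02] are built from extractors of this kind. With $d=O(\log n)$, the best known entropy loss is $k/\mathrm{polylog}\,n$ [DKSS13, TU12]. Iterating those constructions saves only a $\log\log$ factor in the quadratic bound.
* **Small degree.** The lossless expanders of [GUV09] have $m\approx(1+\alpha)k$ and $D=O((nk)^{1+1/\alpha})$; those of [KT22] are similar. For extracting a constant fraction of the entropy, Zuckerman [Zuc07] achieves $d=\log n+O(1)$ when $k=\Omega(n)$. For general $k$ the known bound is $\log n+O(\log k)$ [GUV09]. The nearly linear-degree extractors of [TZS06, SU05] have much shorter output or restrict $k$.
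* **Constant $\ell$.** At distance $\varepsilon$ from capacity, folded Reed–Solomon codes have $L=(\ell/(R+\varepsilon))^{O(1+R/\varepsilon)}$ [BCDZ26]. The recent nonlinear codes of [BCC+26] have $L=O(\varepsilon^{-2}\ell\log(\ell/\varepsilon))$, over alphabets at least exponential in $\ell$.

### New results

**Theorem 1 (main).** For all integers $2\le k\le n$ and all $0<\varepsilon<1/2$, the following can be constructed explicitly with seed length
$$d=O\Big(\log n+\log k\cdot\log\frac{\log k}{\varepsilon}\Big):$$

(a) a $(k,0,\varepsilon)$-hash with $m=k+\log(1/\varepsilon)+O(1)$;

(b) a strong $(k,\varepsilon)$-extractor with $m=k-2\log(1/\varepsilon)-O(1)$.

The entropy loss in (b) is optimal [RT00]. For constant $\varepsilon$ the seed length is $O(\log n+\log k\log\log k)$, which is $O(\log n)$ when $k\le n^{O(1/\log\log n)}$. By (1), part (a) gives codes with alphabet size $O(\ell/\varepsilon^2)$ that are $(1-\alpha,\ell,\ell/(\alpha-\varepsilon))$-list-recoverable for every $\alpha\ge2\varepsilon$.

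The main tool is a new family of $\mathbb F_2$-linear codes.

**Theorem 2.** Let $1\le k\le n$ be integers with $n\ge2$, and let $0<\delta,\varepsilon<1/2$.

(a) There is an explicit $(k,\delta k,\varepsilon)$-hash with $d=\log(n/k)+O(\lambda)$ and $m=O(k+\lambda)$, where $\lambda=\log\frac{\log n}{\delta\varepsilon}$.

(b) For each constant $\alpha>0$ there is an explicit $(k,0,\varepsilon)$-hash with $D=O\big(nk^\alpha(\frac{\log n}{\varepsilon})^{1+\alpha}\big)$ and $m=O_\alpha(k+\log\frac{\log n}\varepsilon)$.

For constant $\delta$ and $\varepsilon$, part (a) gives rate $1/\mathrm{polylog}\,n$ and list size $O(\ell^{1+2\delta})$ for every $\ell$. Part (b) removes a factor of about $k$ from the degree in [GUV09].

**Corollary 3.** For all constants $\alpha,\varepsilon\in(0,1)$ and all $k\le n$, there is an explicit $(k,\varepsilon)$-extractor with $m\ge(1-\alpha)k$ and $d=\log n+O(\log\log n)$.

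Our last result answers the question of [LS25] for constant $\ell$, which is the setting of that paper.

**Theorem 4.** For all $R,\varepsilon>0$ with $R+\varepsilon<1$ there is a constant $C$ with the following property. For every fixed $\ell\ge2$ there is a polynomial-time encodable family of $(1-R-\varepsilon,\ell,C\ell)$-list-recoverable codes with rate at least $R$ and alphabet size at most $\ell^C$.

We do not remove the $\log\log k$ factor in Theorem 1, and we do not obtain constant rate for large $\ell$. In Theorem 4 the exponent of the running time depends on $\ell$. We make no claims about decoding algorithms.

### Ideas and their sources

For Theorem 2 we fold a code along an automorphism of a cyclotomic curve, an idea of Guruswami [Gur10]. We choose the curve so that the automorphism acts as a *small* Frobenius power on one fiber. This supplies the Parvaresh–Vardy relations used in [GUV09] without their loss in rate. The analysis counts zeros of a determinant with multiplicities. For related uses of multiplicities see [DKSS13, TU12], and for determinant arguments about subspaces see [GK16, CDG26].

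Theorem 1 comes from a recursion that squares its precision. Two hashes with relative slack $\delta$ are combined into one with relative slack about $\delta^2$, using the zig-zag step of [GW97, CRVW02]. Theorem 2(a) lets us do this with only $O(\log(1/\delta)+\log\log n)$ extra seed bits.

## 2. Preliminaries

Write $H^\eta_\infty(W)\ge g$ if $W$ is $\eta$-close to a distribution of min-entropy at least $g$. For integer $g$, every distribution of min-entropy at least $g$ is a mixture of uniform distributions on sets of size $2^g$. We use the following published results.

**Fact A** [GUV09]. There is a constant $C_0\ge1$ such that, whenever $2\rho\le n$ and $z\ge C_0\log(n/\zeta)$, there is a $(2\rho,\zeta)$-extractor with $n$ input bits, $z$ seed bits and $\rho$ output bits. It is computable in time $\mathrm{poly}(n,z)$.

**Fact B** [BKSSW10, Raz05, Zuc07]. For all constants $\beta,\gamma>0$ there is a polynomial-time map $\{0,1\}^n\to(\{0,1\}^t)^A$, with $A=O(1)$ and $\Omega(n)\le t\le n$, with this property. On a source of min-entropy $\beta n$, the output is $2^{-\Omega(n)}$-close to a mixture of distributions in each of which some row has min-entropy $(1-\gamma)t$.

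**Fact C** [AGHP92]. If $\rho\ge2\lceil\log(n/\zeta)\rceil$, there is a $\mathrm{poly}(n,\rho)$-time map $G:\{0,1\}^\rho\to\{0,1\}^n$ of *bias* at most $\zeta$. That is, every nontrivial character has expectation at most $\zeta$ in absolute value on its output.

**Fact D** [Zuc07]. For all constants $\alpha,\beta,\varepsilon>0$ there is an explicit $(\beta n,\varepsilon)$-extractor with $d=\log n+O(1)$ and $m\ge(1-\alpha)\beta n$.

Seeded maps are always combined using independent seeds.

**Lemma 5.** Let $F$ be a $(k,r,\varepsilon)$-hash.

1. *(Appending.)* If $F'$ is an $(r,r',\varepsilon')$-hash, then $x\mapsto(F(x),F'(x))$ is a $(k,r',\varepsilon+\varepsilon')$-hash. The same holds if $F'$ is applied to a part of $x$ that determines $x$ within each fiber of each $F_y$.
2. *(Nesting.)* If $F'$ is a $(k,r',\varepsilon')$-hash, then $F'\circ F$ is a $(k,r+r',\varepsilon+\varepsilon')$-hash.

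*Proof.* For part 1, apply the guarantee of $F'$ to each fiber of $F_y$ in $X_y$.

For part 2, fix $y$ and weight each point of $F_y(X_y)$ by its number of preimages in $X_y$. In each fiber of $F'_z$, keep the $\lfloor2^{r'}\rfloor$ heaviest points. Let $O_j$ be the set of points of weight at least $j$. The kept points of $O_j$ form a largest subset of $O_j$ on which $F'_z$ is at most $2^{r'}$-to-one. Their expected number is therefore at least $(1-\varepsilon')|O_j|$. Summing over $j$, the expected kept weight is at least $(1-\varepsilon')|X_y|$. ∎

**Lemma 6.** Let $X$ be uniform on a set, also denoted $X$, and suppose $H_\infty^\eta(F_Y(X))\ge g$. Then there are subsets $X_y$, with $\mathbb E|X_y|\ge(1-2\eta)|X|$, on which all fibers of $F_y$ have size at most $2^{d+1-g}|X|$.

*Proof.* Let $p$ be the total mass of the outputs of probability greater than $2^{1-g}$. There are at most $p2^{g-1}$ such outputs, so $p\le\eta+p/2$. Delete the pairs $(x,y)$ that map to them. ∎

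For a map $\phi$ on a finite set, define $\mathrm{exc}_E(\phi)=\sum_o\max(0,|\phi^{-1}(o)|-E)$. This is the least number of deletions that make $\phi$ at most $E$-to-one. It cannot increase when the fibers are refined.

**Lemma 7.** Let $\mathbb F$ be a field, $P_1,\dots,P_K\in\mathbb F[Z_0,\dots,Z_{s-1}]$, and $z_1,\dots,z_K\in\mathbb F[[t]]^s$. For $\mu\ge1$ put $E=\binom{s+\mu-1}{s}$. Then
$$\operatorname{ord}_t\det\big(P_j(z_i)\big)_{i,j}\ \ge\ \mu\cdot\mathrm{exc}_E\big(i\mapsto z_i(0)\big).$$

*Proof.* Consider the rows in one fiber $z_i(0)=o$, and Taylor-expand $(P_1,\dots,P_K)$ at $o$. There are $E$ monomials of degree less than $\mu$. So each of these rows is an $\mathbb F[[t]]$-combination of $E$ fixed vectors, plus a remainder divisible by $t^\mu$.

Expand the determinant by multilinearity. In a nonzero term, all but at most $E$ rows of each fiber must contribute their remainder. ∎

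## 3. The algebraic construction

Let $h=2^a\ge2$, $s=\lceil k/a\rceil$ and $1\le\mu\le s$. Let $v$ be least with $h^v\ge n$. Put $u=2v$ and $b=h^v+1$. Then $s\le n<b\le hn$ and $u\le4\log n$.

### The curve

Take a generator $g$ of $\mathbb F_{h^u}^*$ and put $S=g/(g+g^{h^v})$. The denominator lies in $\Gamma=\mathbb F_{h^v}^*$, so $S$ generates the cyclic group $\mathbb F_{h^u}^*/\Gamma$ of order $b$. Also $S^{h^v}=S+1$, so $S^2+S\in\mathbb F_{h^v}$.

Fix a basis and regard the elements of $\mathbb F_{h^u}$, including $S$, as $u\times u$ matrices over $\mathbb F_h$. Let $\tau$ be a scalar in an algebraically closed extension of $\mathbb F_h$ that is not an eigenvalue of $S$. Define
$$V_\tau=\{x\ne0:\ x^{(h)}=(S+\tau I)x\},\tag{2}$$
where $x^{(h)}=(x_1^h,\dots,x_u^h)$.

The equations have leading terms $x_i^h$. Their quotient ring therefore has as a basis the $h^u$ *reduced* monomials, those with all exponents below $h$. The Jacobian $S+\tau I$ is invertible, so there are exactly $h^u$ solutions, including zero. The reduced monomials span all functions on the solutions.

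The matrices in $\mathbb F_{h^u}^*$ act freely on $V_\tau$, and hence transitively. Thus **$S$ permutes $V_\tau/\Gamma$ in a single cycle of length $b$.**

### Messages

For each reduced monomial $M$, form $\sum_{\gamma\in\Gamma}M(\gamma x)$. These polynomials are $\Gamma$-invariant, have coefficients in $\mathbb F_h$, and have degree at most $u(h-1)$. Their restrictions span all functions on $V_0/\Gamma$. Choose $b$ of them with linearly independent restrictions, and let $\mathcal M$ be their $\mathbb F_h$-span. Embed $\{0,1\}^n$ linearly in $\mathcal M$.

For $f\in\mathcal M$ and $x\in V_0$,
$$f(Sx)=f(x^{(h)})=f(x)^h.\tag{3}$$
So if $f$ vanishes at one point of $V_0$, it vanishes on all of $V_0$, and then $f=0$. Hence **evaluation at any point of $V_0$ is injective on $\mathcal M$.**

### Encoding

Let $\Theta$ be the least power of two with $\Theta\ge2hsu/(\mu\varepsilon)$. Let $e$ be least with $h^e\ge\Theta+u$, and put $q=h^{2e}$. The equation $\tau^{h^e}=\tau+1$ has $h^e$ solutions. Choose a set $\mathcal T$ of $\Theta$ solutions that are not eigenvalues of $S$.

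For $\tau\in\mathcal T$ we have $\nu=\tau^2+\tau\in\mathbb F_{h^e}$. Iterating (2) gives, for $x\in V_\tau$,
$$x^{(q)}=\prod_{i<2e}(S+\tau^{h^i}I)\,x=\prod_{i<e}(S^2+S+\nu^{h^i}I)\,x.$$
The last product is a polynomial in $S^2+S$ with coefficients in $\mathbb F_h$. It is nonzero, so it belongs to $\Gamma$. Therefore $f(x)^q=f(x^{(q)})=f(x)$, that is, $f(x)\in\mathbb F_q$ for all $f\in\mathcal M$.

Fix a point $x_\tau\in V_\tau$ for each $\tau\in\mathcal T$. Let $J$ be the least power of two with $Js\ge b$. Define
$$F_{\tau,j}(f)=\big(f(S^{js+i}x_\tau)\big)_{0\le i<2s}\in\mathbb F_q^{2s}\qquad(\tau\in\mathcal T,\ 0\le j<J).$$
Since $Js<2b$ and $h^e\le2h\Theta$,
$$D=\Theta J=O\Big(\frac{h^2n\log n}{\mu\varepsilon}\Big),\qquad m\le4s\log(2h\Theta).\tag{4}$$

All points used have coordinates in the extension of $\mathbb F_q$ of degree $h^u-1\le(hn)^2$. Fields of characteristic two can be constructed in deterministic polynomial time [Sho90], and (2) is an $\mathbb F_2$-linear system. So $F$ is computable in time $\mathrm{poly}(n,h,1/\varepsilon)$.

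### Analysis

**Proposition 8.** $F$ is a $(k,\log E,\varepsilon)$-hash, where $E=\binom{s+\mu-1}s$.

*Proof.* Let $X\subseteq\mathcal M$ have size $K\le2^k\le h^s$. For $0\le j<K$ with base-$h$ digits $j_i$, put $P_j(Z)=\prod_{i<s}Z_i^{j_i}$. Define
$$\Phi(x)=\det\Big(P_j\big(f(x),f(Sx),\dots,f(S^{s-1}x)\big)\Big)_{f\in X,\ j<K}.$$
This polynomial has degree at most $Ksu(h-1)^2$. At $x\in V_0$, equation (3) turns the matrix into the Vandermonde matrix $(f(x)^j)$, whose nodes are distinct. So $\Phi$ has no zero on $V_0$.

Let $T$ be an indeterminate, and set $\mathcal N(T)=\prod_{x\in V_T}\Phi(x)$. Consider the quotient of $\overline{\mathbb F}_h[T][x]$ by the equations (2) with $\tau=T$. Its ideal $(x_1,\dots,x_u)$ is free over $\overline{\mathbb F}_h[T]$, with the nonconstant reduced monomials as a basis. The determinant of multiplication by $\Phi$ on this ideal is $\mathcal N$. Thus $\mathcal N$ is a polynomial, and $\mathcal N(0)=\prod_{x\in V_0}\Phi(x)\ne0$.

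*Degree of $\mathcal N$.* Extend the valuation $-\deg_T$ to the algebraic closure of $\overline{\mathbb F}_h(T)$. For $x\in V_T$, let $\omega=\max_i\deg_Tx_i$. Equation (2) gives $h\omega\le1+\omega$, so $\omega\le1/(h-1)$. Hence
$$\deg\mathcal N\le(h^u-1)Ksuh.$$

*Zeros of $\mathcal N$.* Fix $\tau\in\mathcal T$. By Hensel's lemma, each $x\in V_\tau$ lifts to a solution $\tilde x\in\overline{\mathbb F}_h[[T-\tau]]^u$. These $h^u-1$ lifts are all the points of $V_T$.

Let $\xi(x)$ be $\mathrm{exc}_E$ of the map $f\mapsto(f(S^ix))_{i<s}$ on $X$. Lemma 7 gives $\operatorname{ord}_{T-\tau}\Phi(\tilde x)\ge\mu\xi(x)$. Comparing the number of zeros of $\mathcal N$ with its degree,
$$\mu\sum_{\tau\in\mathcal T}\mathbb E_{x\in V_\tau}\xi(x)\le Ksuh.\tag{5}$$

*Folding.* For each $i<s$, the symbol $F_{\tau,j}(f)$ contains the window of length $s$ starting at $S^{js+i}x_\tau$. So $\mathrm{exc}_E(F_{\tau,j}|_X)\le\xi(S^{js+i}x_\tau)$. The $Js\ge b$ indices $js+i$ cover each residue modulo $b$ at most twice. Averaging and using (5),
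$$\mathbb E_{\tau,j}\,\mathrm{exc}_E(F_{\tau,j}|_X)\le\frac{2Ksuh}{\mu\Theta}\le\varepsilon K.\qquad∎$$

**Proof of Theorem 2.** (a) Let $h$ be the least power of two that is at least $16\log n/(\delta\varepsilon)$, and let $\mu=\lceil\delta s/2\rceil$. Then $\Theta=O(h^2)$. By (4), $D=O(h^4n/k)$ and $m=O(k+a)$.

If $\mu=1$, then $E=1$. Otherwise $s\ge2$, so $sa\le2k$. With $j=\mu-1\le\delta s/2$,
$$E\le(6s/j)^j\le(12/\delta)^{\delta s/2}\le h^{\delta s/2}\le2^{\delta k}.$$

(b) Take $\mu=1$, so that $E=1$. Let $h$ be the least power of two that is at least $2(k\log n/\varepsilon)^{\alpha/2}$. Then $\Theta=h^{O_\alpha(1)}$, and (4) gives the claim. ∎

**Proof of Corollary 3.** If $k\le\log n$, output seed bits. Otherwise apply Theorem 2(a) with $\delta=\alpha/2$ and error $\varepsilon/2$. This uses $\log(n/k)+O(\log\log n)$ seed bits. It produces $O(k)$ bits that are $\varepsilon/2$-close to having min-entropy $(1-\alpha/2)k$. Fact D finishes the extraction with $\log k+O(1)$ more seed bits. ∎

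## 4. Nearly uniform blocks from short seeds

In Sections 4 and 5, fix an upper bound $N\ge4$ on all input lengths and an error parameter $0<\eta<1/2$. Put
$$\Lambda=\log(N/\eta),\qquad\sigma=\log\big((\log N)/\eta\big).$$
All maps below are computable in time $\mathrm{poly}(N/\eta)$. Each seed in this section has length $O(\Lambda)$, and is much shorter when the lengths involved are comparable.

**Lemma 9.** For every constant $0<\gamma<1/2$ there is $c>0$ such that the following holds for all integers $\Lambda/c\le\kappa\le n\le N$. There is a seeded map $B$ on $n$ bits, with output length $t\in[c\kappa,\kappa]$ and seed length $O_\gamma(\log(n/\kappa)+\sigma)$, such that
$$H_\infty(X)\ge\kappa\ \Longrightarrow\ H_\infty^{3\eta}(B_Y(X))\ge(1-\gamma)t.$$

*Proof.* We may assume that $X$ is uniform on $2^\kappa$ points. Theorem 2(a) with $\delta=1/3$ maps $X$ to $C\kappa$ bits that are $\eta$-close to having min-entropy $\kappa/2$. Here $C\ge1$ is an absolute constant.

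Apply Fact B with parameter $\gamma'=\gamma/(4C)$. This gives $A=O_\gamma(1)$ rows of length $t_1$, where $\Omega_\gamma(\kappa)\le t_1\le C\kappa$. The added error is at most $\eta$ if $c$ is small.

We combine the rows with the curve merger of [DW11]. Let $q=2^p$ be the least power of two that is at least $(6A/\eta)^{1/\gamma'}$, and let $s=\lceil t_1/p\rceil$. View the rows as elements of $\mathbb F_{q^s}$. Let $f\in\mathbb F_{q^s}[T]$, of degree less than $A$, interpolate them at fixed distinct points $\tau_1,\dots,\tau_A\in\mathbb F_q$. Output $f(\tau)$ for a uniform $\tau\in\mathbb F_q$.

By convexity, we may assume that $f$ is uniform on $K=2^{\lfloor(1-\gamma')t_1\rfloor}$ polynomials that take distinct values at one of the interpolation points. Let $f_i$ be $f$ with its coefficients raised to the power $q^i$. Then $f_i(\tau)=f(\tau)^{q^i}$ for $\tau\in\mathbb F_q$.

Define the monomials $P_j$ as in Proposition 8, now in base $q$. The determinant $\det(P_j(f_0,\dots,f_{s-1}))_{f,\,j<K}$ has degree at most $KqsA$. At that interpolation point it is a nonzero Vandermonde determinant. Lemma 7 with $\mu=\lceil sA/\eta\rceil$ therefore gives
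$$\mathbb E_\tau\,\mathrm{exc}_E(f\mapsto f(\tau))\le\eta K,\qquad E\le(6A/\eta)^s\le q^{\gamma's}.$$

So, up to a further error $\eta$, the output has min-entropy at least $\log(K/E)$. Its length is $sp\le t_1+p$. Its length minus its min-entropy is thus at most $2\gamma't_1+3p$, which is at most $3\gamma't_1$ if $c$ is small.

Truncate the output to $t=\min(t_1,\kappa)\ge t_1/C$ bits. Truncation does not increase length minus min-entropy, and $3\gamma't_1\le\gamma t$. ∎

We next use one such block as an imperfect seed for extracting from another.

**Lemma 10.** There is a constant $C_1$ such that the following holds for all integers with $C_1\Lambda\le t\le\rho$ and $C_1\rho\le n\le N$. There is a seeded map $R$ from $n$ bits to $\rho$ bits, with seed length $O(\log(n/t)+\sigma)$, such that
$$H_\infty(X)\ge C_1\rho\ \Longrightarrow\ H_\infty^{O(\eta)}(R_Y(X))\ge\rho-t.$$

*Proof.* Let $\gamma=1/(4C_0)$, let $c$ be given by Lemma 9, and let $C_1$ be a large even integer. Apply Lemma 9 to $X$ twice:

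* with $\kappa=C_1\rho/2$, obtaining $U$;
* with $\kappa=t$, obtaining $Z$ of length $z\in[ct,t]$.

We have $H^{3\eta}_\infty(U)\ge2\rho$. Except with probability $\eta$ over $U$, the conditional min-entropy of $X$ is at least $C_1\rho/2-\log(1/\eta)\ge t$. Hence $(U,Z)$ is $O(\eta)$-close to a pair $(U^*,Z^*)$ in which $H_\infty(U^*)\ge2\rho$ and $Z^*$ has min-entropy at least $(1-\gamma)z$ given every value of $U^*$.

Since $z\ge2C_0\log N$, Fact A gives an extractor $\mathrm{Ext}$ for $U^*$ with $z$ seed bits, $\rho$ output bits and error $\zeta=2^{-z/(2C_0)}$. Output $\mathrm{Ext}(U,Z)$.

Let $P$ be the distribution of $\mathrm{Ext}(U^*,\cdot)$ with an independent uniform seed. The distribution of $\mathrm{Ext}(U^*,Z^*)$ is pointwise at most $2^{\gamma z}P$. The values with $P$-probability above $2^{1-\rho}$ have $P$-mass at most $2\zeta$. Under $\mathrm{Ext}(U^*,Z^*)$ they therefore have mass at most $2^{\gamma z+1}\zeta\le\eta$. Every other value has probability at most $2^{\gamma z+1-\rho}\le2^{t-\rho}$. ∎

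The next lemma reduces hashing on $k+\Delta$ bits to hashing on $O(\Delta)$ bits, wasting only $t$ bits.

**Lemma 11.** There is an integer constant $C_2$ such that the following holds for all integers with $C_2\Lambda\le t\le\Delta$ and $C_2\Delta<k+\Delta\le N$. Write a $(k+\Delta)$-bit input as $(x_1,x_2)$, where $x_2$ has $C_2\Delta$ bits. There is a seeded map $g$, with seed length $O(\log(\Delta/t)+\sigma)$, such that
$$(x_1,x_2)\mapsto x_1\oplus g_y(x_2)$$
is a $\big(k,\ (C_2-1)\Delta+t,\ O(\eta)\big)$-hash.

*Proof.* Put $\rho=4\Delta$ and $M=2^{(C_2-1)\Delta}$. Then $x_1$ ranges over $2^k/M$ values. Let $G$ map $\rho$ bits to strings of the length of $x_1$, with bias at most $2^{-\Delta}$ (Fact C).

Let $R$ be given by Lemma 10 on $C_2\Delta$ bits, with parameter $t'=\lfloor t/10\rfloor$. Its seed length $d$ is $O(\Lambda)$, with a constant independent of $C_2$. Choose $C_2\ge4C_1+5$ large enough that $t'\ge\max(C_1\Lambda,d+1)$. Set $g_y=G\circ R_y$.

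Let $|X|\le2^k$, and let $\phi(x_1)$ be the size of the row $\{x_2:(x_1,x_2)\in X\}$. Call a row *light* if its size is less than $2^{C_1\rho}$, and *heavy* otherwise. An output can come from at most $2^\rho$ rows. So light rows contribute at most $2^{(C_1+1)\rho}\le M$ points to each fiber.

Apply Lemmas 10 and 6 to each heavy row. After deleting an expected $O(\eta)$ fraction of the row, each value of $R_y$ occurs in it at most $2^{t/4-\rho}\phi(x_1)$ times. The number $n_y(o)$ of surviving points from heavy rows with output $o$ therefore satisfies
$$n_y(o)\le2^{t/4}\,\mathbb E_r\,\phi(o\oplus G(r)).$$
By Parseval's identity and $\phi\le2^{C_2\Delta}$,
$$\sum_on_y(o)^2\le2^{t/2}\Big(\frac{M|X|^2}{2^k}+2^{-2\Delta}\sum_{x_1}\phi(x_1)^2\Big)\le2^{t/2+1}M|X|.$$

Delete these points whenever $n_y(o)>2^{t-1}M$. This removes at most $2^{2-t/2}|X|\le\eta|X|$ points. Every fiber now has size at most $2^{t-1}M+M\le2^tM$. ∎

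## 5. Proof of Theorem 1

For integers $k\le n$ and $w$, an *$(n,k,w)$-scheme with error $\varepsilon$* is a $(k,w,\varepsilon)$-hash on $n$ bits whose output has at most $k+w$ bits. Its *ratio* is $Q=n/w$.

**Proposition 12.** Let $I=\lceil\log\log N\rceil$ and $w_0=C_5I\lceil\Lambda\rceil$, where $C_5$ is a large integer constant. For all $k\le n\le N/2$ there is an $(n,k,w_0)$-scheme with seed length $O(\sigma\log N)$ and error $O(\eta\log N)$.

*Proof.* We build schemes recursively. We check at the end that every call has $w\ge w_0/2$ and $n\le N/2$. The constant $Q_0$ is fixed below, and $C_5$ is chosen last.

**Base case: $Q\le Q_0$.** If $n\le w$, use the identity. Otherwise take $B$ from Lemma 9, with $\kappa=\lfloor w/2\rfloor$ and $\gamma=1/(8Q_0)$. Its output length satisfies $\Omega(w)\le t\le w/2$. Its seed length $d=O(\sigma)$ satisfies $d+1\le\gamma t$ when $C_5$ is large.

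By Lemma 6, for every $k'$, the map $B$ is a
$$\big(k',\ \max\{w,\ k'-(1-2\gamma)t\},\ O(\eta)\big)\text{-hash}.$$
(Sets of size below $2^\kappa$ need no argument.) Append $\lceil k/((1-2\gamma)t)\rceil=O(1)$ copies of $B$. The result is a $(k,w,O(\eta))$-hash with seed length $O(\sigma)$. Its output length is at most $(1+4\gamma)k+t\le k+w$.

**Recursive case: $Q>Q_0$.** Put $w'=\lceil\sqrt{nw}\rceil$ and $t=\lfloor w/(4I)\rfloor$. Then $t\ge C_2\Lambda$.

1. Apply an $(n,k,w')$-scheme, built recursively.
2. Append a $(w',t,\eta)$-hash from Theorem 2(a). It has $O(w'+\Lambda)\le C_3w'$ output bits, for an absolute integer $C_3$. By Lemma 5 we now have a $(k,t,\cdot)$-hash. Pad its output to $k+\Delta$ bits, where $\Delta=(C_3+1)w'$.
3. If $k+\Delta>C_2\Delta$, write this output as $(x_1,x_2)$ and apply Lemma 11 to it. Then append a $(C_2\Delta,k',w-2t)$-scheme applied to $x_2$, built recursively, where $k'=(C_2-1)\Delta+t$.
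4. If instead $k+\Delta\le C_2\Delta$, pad the output of step 2 to $C_2\Delta$ bits and apply a $(C_2\Delta,k,w-2t)$-scheme, built recursively.

In step 3, $x_2$ determines $x_1$ within each fiber of $x_1\oplus g_y(x_2)$. So by Lemma 5, step 3 is a $(k,w-2t,\cdot)$-hash. Its output length is at most
$$(k+\Delta-C_2\Delta)+k'+(w-2t)=k+w-t.$$
Step 4 satisfies the same bounds. Nesting with steps 1 and 2 gives an $(n,k,w)$-scheme.

Apart from the two recursive calls, the error is $O(\eta)$. The additional seed length is $O(\log(n/t)+\sigma)=O(\log Q+\sigma)$.

**Solving the recursion.** Put $C_4=4C_2(C_3+1)$ and $Q_0=2C_4^2$. Both recursive calls have ratio at most $C_4\sqrt Q$. Also $C_2\Delta\le C_4n/(2\sqrt Q)\le n$. So the input lengths of recursive calls never increase, and $k+\Delta\le 2n\le N$.

A call at depth $j$ has $\log(Q/C_4^2)\le2^{-j}\log N$. Hence the depth is at most $I$, and there are $O(\log N)$ calls. Every call has $w\ge w_0(1-\frac1{2I})^I\ge w_0/2$, as required.

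The total error is $O(\eta\log N)$. The total seed length is
$$\sum_{j\le I}2^j\cdot O(2^{-j}\log N+\sigma)=O(\sigma\log N).\qquad∎$$

The remaining slack is small enough to pay for with seed bits, as in [GW97].

**Lemma 13.** For $m\le n$ and $0<\zeta\le1$, there is an explicit seeded map from $n$ bits to $m$ bits, with seed length $O(n-m+\log(2n/\zeta))$, with the following property. In every set $X$, the expected number of colliding ordered pairs of distinct points is at most $2^{-m}|X|^2+\zeta|X|$.

*Proof.* Let $p=n-m$, and write the input as $(x_1,x_2)$ with $x_2\in\{0,1\}^p$. Output $x_1\oplus G(R_y(x_2))$. Here $G$ has bias at most $(\zeta2^{-p})^{1/2}$, and $R_y$ is a pairwise independent family of functions into the domain of $G$.

Points with the same $x_2$ never collide. For $x_2\ne x_2'$, the sum of the two shifts has bias at most $\zeta2^{-p}$. Suppose the corresponding slices of $X$ have sizes $A$ and $A'$. By Parseval and Cauchy–Schwarz, they produce at most $2^{-m}AA'+\zeta2^{-p}\sqrt{AA'}$ collisions in expectation. Sum over pairs of slices, using $(\sum\sqrt A)^2\le2^p|X|$. ∎

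**Proof of Theorem 1.** Put $d^*=\log n+\log k\cdot\log((\log k)/\varepsilon)$. We first build a $(k,0,\varepsilon/2)$-hash $F$ with seed length $O(d^*)$ and output length $k+O(d^*)$.

Apply Theorem 2(b) with $\alpha=1$ and error $\varepsilon/8$. The seed has $O(\log(n/\varepsilon))$ bits. The output has $n_0=O(k+\log(n/\varepsilon))$ bits, and we may assume $n_0\ge k$. If $k\le\log(n/\varepsilon)$, this map serves as $F$.

Otherwise $n_0=O(k)$. Set $N=2n_0$ and $\eta=\varepsilon/(C\log N)$ for a large constant $C$. Then $w_0=O(\sigma\log N)=O(d^*)$. If $n_0\le w_0$, the map already built serves as $F$. If not, take the $(n_0,k,w_0)$-scheme of Proposition 12 and append a $(w_0,0,\varepsilon/8)$-hash from Theorem 2(b). The latter has $O(w_0)$ output bits and $O(\log(k/\varepsilon))$ seed bits. Nesting with the first map gives $F$.

Pad the output of $F$ to at least $k+\lceil\log(4/\varepsilon)\rceil$ bits. Each of the following applications of Lemma 13 costs $O(d^*)$ seed bits.

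(a) Take $m=k+\lceil\log(4/\varepsilon)\rceil$ and $\zeta=\varepsilon/4$. Then Lemma 13 gives a $(k,0,\varepsilon/2)$-hash. Nest it with $F$.

(b) Take $m=k-2\lceil\log(1/\varepsilon)\rceil-1$, which we may assume is positive, and $\zeta=1$. We may also assume that the source is uniform on $2^k$ points. On average over $y$, its image under $F_y$ is $\varepsilon/2$-close to a uniform distribution on $2^k$ points.

On such a distribution, the map of Lemma 13 has average collision probability at most $2^{-m}+2^{1-k}$. By Cauchy–Schwarz, its average distance from uniform is at most $\frac12\sqrt{2^{m+1-k}}\le\varepsilon/2$. The composition is therefore a strong $(k,\varepsilon)$-extractor. ∎

## 6. Constant input lists: proof of Theorem 4

This section is independent of the previous ones. It iterates the composition step of [BCC+26]. The new ingredient is Lemma 14, which makes successive rounds improve each other.

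Fix a constant $r$. Linear maps $\pi_1,\dots,\pi_D:\mathbb F_q^k\to\mathbb F_q^s$ form a *$\tau$-design* if $\mathbb E_i\dim(U\cap\ker\pi_i)\le\tau\dim U$ for all subspaces $U$ of dimension at most $r$. The *rate* of the design is $k/(Ds)$. We use two known results.

* **Designs** [GK16]. Fix $0<\rho<\tau<1$. For every large enough constant $s$, all large $k$ and all $q>k/\rho$, folded Reed–Solomon codes give an explicit $\tau$-design of rate at least $\rho$.
* **Entropic Brascamp–Lieb** (see [BCDZ26]). For a $\tau$-design and a random variable $B$ supported on at most $r$ points, Shannon entropy satisfies $\mathbb E_iH(\pi_iB)\ge(1-\tau)H(B)$.

Call a set *$K$-sparse* if each of its subsets $X$ with $|X|\le r$ spans a space of dimension at least $|X|/K$.

**Lemma 14.** There is an absolute constant $c>0$ with the following property. If $X$ is $K$-sparse, $K\ge2$, $|X|\le r$ and $\tau\le c/\log K$, then every $\tau$-design satisfies $\mathbb E_i|\pi_iX|\ge|X|/2$.

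*Proof.* Let $X$ be a minimal counterexample. Comparing $X$ with $X\setminus\{x\}$ shows that each $x\in X$ collides with another point of $X$ for more than half of the indices $i$.

Put $V=\operatorname{span}X$ and $W_i=V\cap\ker\pi_i$. Choose independent uniform indices $i_1,i_2,\dots$, and let $U_j=W_{i_1}+\dots+W_{i_j}$. For fixed $x\in X$, let $B_j=X\cap(x+U_j)$.

Suppose $|B_j|\le2^{1/(4\tau)}$. By the entropy inequality, the expected fraction of $B_j$ that collides inside $B_j$ under $\pi_{i_{j+1}}$ is at most $\tau\log|B_j|\le1/4$. Let $z$ be the fraction that collides in $X$ but not in $B_j$. Then $\mathbb Ez\ge1/4$.

These points have distinct partners outside $B_j$, so $|B_{j+1}|\ge(1+z)|B_j|$. Since $1/(1+z)\le1-z/2$ on $[0,1]$, the conditional expectation of $1/|B_{j+1}|$ is at most $\frac78/|B_j|$. It follows that
$$\mathbb E\,\frac1{|B_j|}\le\theta:=(7/8)^j+2^{-1/(4\tau)}.$$
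Summing over $x$, the expected number of cosets of $U_j$ that meet $X$ is at most $\theta|X|$. Hence $\mathbb E\dim(V/U_j)\le\theta|X|$.

Take $j=\lfloor1/(2\tau)\rfloor$, and let $\omega=\mathbb E_i\dim W_i$. The design property gives $\omega\le\tau\dim U_j+\dim(V/U_j)$. Since $\mathbb E\dim U_j\le j\omega$, taking expectations yields $\omega\le2\theta|X|$. Therefore $\dim V\le(2j+1)\theta|X|$. For small $c$ this is less than $|X|/K$, a contradiction. ∎

Let $\beta$ be a small multiple of $\varepsilon$, and let $r$ be large in terms of $\ell$ and $\beta$. Let $q=O(k)$ be a power of two that is large enough for all the designs below.

**Step 1: halving the sparsity.** Suppose messages are encoded injectively into a $K$-sparse subset of $\mathbb F_q^k$, with $K\ge40$. Take a $\tau$-design of rate $\tau/2$, where $\tau=c/\log K$. Choose $s$ large enough that $b=\lceil20s/K\rceil$ satisfies $2r\le b\le s$.

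There is a function $g:\mathbb F_q^s\to\mathbb F_q^b$ whose graph is $(K/4)$-sparse. To see this, let $d\ge0$ and $y=\lfloor Kd/4\rfloor+1\le r$. For random $g$, the expected number of pairs consisting of a $d$-dimensional subspace and $y$ graph points in it is at most $q^{(s+b)d+dy-by}$. This is at most $q^{-b}$ for $d=0$ and at most $q^{-sd/2}$ otherwise, so the sum over $d$ is below 1. The method of conditional expectations finds $g$ in time $q^{O(1)}$.

Replace each encoded message $x$ by $(x,g(\pi_1x),\dots,g(\pi_Dx))$. By Lemma 14, any set $X$ of at most $r$ new points has a linear image consisting of at least $|X|/2$ points of the graph of $g$. So the new set is $(K/2)$-sparse. The length has grown by a factor $1+O((\log K)/K)$.

Start from $\{1\}\times\mathbb F_q^{k-1}$, which is $r$-sparse, and repeat until $K\le K_\beta$. The terms $(\log K)/K$ grow geometrically. So for a suitable $K_\beta$, **depending only on $\beta$**, the total length grows by a factor of at most $1+\beta$.

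**Step 2: a high-rate code.** Encode the sparse set with a $(1-\beta/2)$-design of rate $1-\beta$. Put $\gamma=\beta/(4K_\beta)$. Every set $X$ of at most $r$ encoded messages satisfies
$$\mathbb E_i|\pi_iX|\ge(\beta/2)\dim\operatorname{span}X\ge2\gamma|X|.$$
If all of them are within relative distance $\gamma$ of lists of size $\ell'$, then also $\mathbb E_i|\pi_iX|\le\ell'+\gamma|X|$. So the code is $(\gamma,\ell',\ell'/\gamma)$-list-recoverable whenever $\ell'/\gamma<r$. It has rate $1-O(\beta)$ and symbols of $O(\log k)$ bits.

**Step 3: reducing the alphabet.** By Markov's inequality, concatenation preserves guarantees of the form $(\gamma,\ell',\ell'/\gamma)$, with the values of $\gamma$ multiplied. Three levels of the code of Step 2 leave symbols of $O(\log\log\log k)$ bits.

For a fourth level, use exhaustive search to find a $(\beta/2,\ell',O(\ell'/\beta))$-list-recoverable code of rate $1-\beta$ and alphabet size $(\ell')^{O(1/\beta)}$. Random codes have these parameters.

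The result has rate $1-O(\beta)$ and alphabet size $(\ell')^{O(1/\beta)}$. It is $(\gamma',\ell',\ell'/\gamma')$-list-recoverable, where $\gamma'$ depends only on $\beta$.

**Step 4: reaching capacity.** Apply the transformation of [AEL95]. Take an inner code of constant length $A$, rate $R+\varepsilon/4$ and alphabet size $\ell^{O(1/\varepsilon)}$ that is $(1-R-\varepsilon/2,\ell,\ell')$-list-recoverable with $\ell'=O(\ell/\varepsilon)$. Random codes again have these parameters.

Group the symbols of the code of Step 3 into inner messages and encode each one. Send the inner symbols along the edges of an explicit $A$-regular bipartite expander with normalized second eigenvalue $O(A^{-1/2})$. Each right vertex collects its $A$ symbols into one new symbol.

Suppose a codeword has agreement at least $R+\varepsilon$ with the input lists. By the expander mixing lemma, all but an $O(1/(A\varepsilon^2))$ fraction of its inner blocks have agreement at least $R+\varepsilon/2$. Choose $A$, independently of $\ell$, so that this fraction is at most $\gamma'$ and rounding in the grouping costs at most $\beta$ in rate.

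Inner list recovery then gives lists of size $\ell'$ within distance $\gamma'$ of the outer codeword. There are at most $\ell'/\gamma'=O_{R,\varepsilon}(\ell)$ such codewords. The rate is $(R+\varepsilon/4)(1-O(\beta))\ge R$, and the alphabet size is $\ell^{O(A/\varepsilon)}$. ∎
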